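\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\inte}{\operatorname{int}}
\def\co{\colon\thinspace}

\begin{document}

\title[Non-tame surface covers]{Non-tame surface covers of closed\\ hyperbolic 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Bonahon's tameness theorem has no analogue in dimension four.

Finitely generated Kleinian groups in $\Hyp^4$ need not be finitely presented, so Marden's tameness conjecture fails there for an algebraic reason. This leaves the question of whether it holds for groups with no such defect, and in particular for the fundamental groups of closed surfaces and closed hypersurfaces.

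We construct a closed hyperbolic 4--manifold with two covers that are not homeomorphic to interiors of compact manifolds. One is homotopy equivalent to a closed surface, and the other to a closed hyperbolic 3--manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A theorem of Bonahon~\cite{bonahon} says that a complete hyperbolic 3--manifold with the fundamental group of a closed surface is tame. Agol~\cite{agol:tame} and Calegari--Gabai~\cite{cg} later proved Marden's conjecture, which extends this to all finitely generated groups. In dimension four, finite generation is too weak a hypothesis. Kapovich and Potyagailo~\cite{kp} found finitely generated discrete groups that are not finitely presented, and Bowditch and Mess~\cite{bm} found such groups inside cocompact lattices. The quotient manifolds cannot be tame, because no compact manifold has their fundamental group.

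What remains of Marden's conjecture in higher dimensions is the question of whether a complete hyperbolic manifold with the homotopy type of a finite complex must be tame (see~\cite{kapovich:survey} for a survey of finiteness problems in higher dimensions). Its most basic cases are the two natural readings of Bonahon's theorem, in which the manifold is homotopy equivalent to a closed surface, or to a closed manifold of one dimension less. Groups of finite type are known to misbehave in other ways. There is a finitely generated free group with infinitely many cusps~\cite{kapovich:cusps}, there are free groups without Cannon--Thurston maps~\cite{noct}, and there are fibers of hyperbolic 5--manifolds~\cite{imm}. To our knowledge, however, no non-tame hyperbolic manifold homotopy equivalent to a closed manifold was known in any dimension. Nor do we know of an earlier non-tame cover of a closed hyperbolic manifold that has finite homotopy type.

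Here we show that both readings of Bonahon's theorem are false in dimension four, even for covers of closed manifolds.

A related point of view appears in a paper of Barnard~\cite{barnard}. He treats the degeneration of a surface subgroup $H$ of a hyperbolic group $G$ as a coarse property of the pair $(G,H)$, and separates the part of Bonahon's argument that depends only on this pair from the part that needs an ambient 3--manifold. Since the degeneration belongs to the pair, it persists in every space on which $G$ acts convex cocompactly, and we are free to choose the topology of that space. We take $H$ to be a fiber in a 3--manifold group $G$, and let $G$ act on $\Hyp^4$ so that the boundary of the quotient is knotted along a curve of $H$. The degenerate ends then carry copies of the knot out to infinity.

Two comments are in order. First, convex cocompact actions of 3--manifold groups on $\Hyp^4$ with knotted boundary are not new. They go back to Apanasov and Tetenov~\cite{at}. We build our own because we need one inside a cocompact lattice, with control on the position of the knot. Second, it is not enough for our argument to take an arbitrary virtual fiber in such an example. We need the knot to lift to a closed curve in the infinite cyclic cover, and we arrange this with a computation of the Thurston norm.

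\subsection{Definitions and Notation}\label{basic}

A manifold is \emph{tame} if it is homeomorphic to the interior of a compact manifold with boundary.

Let $W$ be the group generated by reflections in the sides of the compact right-angled 120--cell in $\Hyp^4$. The translates of the 120--cell are \emph{tiles}, and the hyperplanes fixed by reflections of $W$ are \emph{walls}. The commutator subgroup $W_0$ of $W$ has finite index, is torsion-free, and preserves orientation. Thus
\[N=\Hyp^4/W_0\]
is a closed orientable hyperbolic 4--manifold.

A \emph{polyhedron} is a convex union of tiles, and its \emph{facets} are its maximal 3--dimensional faces. Each facet $f$ lies in a wall. This wall bounds an \emph{inner} half-space, which contains the polyhedron, and an \emph{outer} one. We let $B_f\subset S^3=\partial\Hyp^4$ be the closed ball at infinity of the outer half-space. Near each of its points a polyhedron is modeled on an orthant $[0,\infty)^k\times\R^{4-k}$. Hence any union of facets is a 3--manifold, whose boundary is its intersection with the remaining facets. The \emph{nerve} of a set of facets has one simplex for each finite subset with a common point.

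Our main result is the following.

\begin{thm}\label{thm:main}
There are subgroups $H\leq\Gamma\leq\pi_1(N)$ such that $H$ is the fundamental group of a closed orientable surface, $\Gamma$ is the fundamental group of a closed orientable hyperbolic 3--manifold, and neither $\Hyp^4/H$ nor $\Hyp^4/\Gamma$ is tame.
\end{thm}

\begin{rem}
The subgroup $H$ is simply degenerate in the sense of~\cite{barnard}. Indeed, it is the fiber group of a surface bundle whose stable letter acts on $\Hyp^4/H$ as a covering translation of infinite order. The images of an essential simple closed curve under powers of the monodromy are simple, and their geodesic representatives leave every compact set. So the example has the geometric property that Bonahon establishes in dimension three. What fails is the passage from that property to topological tameness.

The construction is special to dimension four. It says nothing about free groups, or about manifolds of dimension five or more.
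\end{rem}

\subsection{Structure of the paper}\label{outline}

Section~\ref{walls} collects some facts about walls and proves the mirror lemma, which turns a contractible family of facets into a closed 3--manifold subgroup of $W$. In Section~\ref{necklace} we apply it to a knotted necklace of facets, and then find a virtual fiber containing the core of the necklace. This defines $H$. Section~\ref{trap} contains Proposition~\ref{prop:trap}, which is the obstruction to tameness. In Section~\ref{proof} we apply the mirror lemma a second time to obtain $\Gamma$, and deduce Theorem~\ref{thm:main}.

\subsection{Acknowledgements}\label{ack}

Several ingredients are due to others. Periodic wild arcs are used as in~\cite{at}, and necklaces of spheres as in~\cite{glt}. The use of fiber subgroups in $\Hyp^4$ goes back to~\cite{kp,bm}. The polyhedral hulls of Section~\ref{walls} are those of Scott~\cite{scott} and Agol--Long--Reid~\cite{alr}, and the mirror lemma is a form of Davis's reflection trick~\cite{davis}. Lemma~\ref{lem:slab} combines the Morse theory of~\cite{bb} with the weighted Delaunay complex of~\cite{edels}. We use geometrization, including the Poincar\'e conjecture, freely.

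\section{Walls and Mirrors}\label{walls}

The facts in the first two lemmas are standard, and we include their short proofs.

\begin{lem}\label{lem:walls}
\begin{enumerate}
\item Two distinct walls are orthogonal or have disjoint closures in $\Hyp^4\cup S^3$.
\item If two disjoint walls both meet each of two other walls, then the latter two meet.
\item If some facets of a polyhedron lie in pairwise intersecting walls, then these facets have a common point.
\item There is a constant $c$ such that any point at distance at least $c$ from a closed convex set $Z$ is strictly separated from $Z$ by a wall.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because the 120--cell is right-angled and $W$ has no parabolics. In (2), each of the latter two walls contains the common perpendicular of the first two.

For (3), let $f$ be a facet of a polyhedron $C$. The wall of any other facet is either orthogonal to the wall of $f$, or has that wall in its inner half-space. Hence orthogonal projection to the wall of $f$ carries $C$ into $f$. It also preserves each wall orthogonal to that of $f$. Projecting to the given walls one after another produces a common point.

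For (4), let $v$ be a unit tangent vector, and let $O_v$ be the open half-space orthogonal to $v$ into which $v$ points. The ray along $v$ crosses infinitely many walls transversely. By local finiteness, one of them has small visual diameter from the base point, and so lies in $O_v$. The same wall works for all vectors near $v$. By cocompactness there is a $c$ such that, for every $v$, the ray along $v$ crosses a wall contained in $O_v$ before time $c$. Now apply this to the shortest segment from $Z$ to the given point.
\end{proof}

In particular, two facets $f,f'$ of a polyhedron meet if and only if their walls meet, and this happens if and only if $B_f$ meets $B_{f'}$.

Let $\Delta\leq W_0$ be a nontrivial convex cocompact subgroup of infinite index. Write $\Omega\subset S^3$ for its domain of discontinuity and $Z_\Delta$ for the convex hull of its limit set. Fix $o\in Z_\Delta$, and give $S^3$ the visual metric from $o$. For $R>0$, let $C_R$ be the intersection of all closed half-spaces that are bounded by walls and contain the closed $R$--neighborhood of $Z_\Delta$. This is a $\Delta$--invariant polyhedron. By Lemma~\ref{lem:walls}(4) it lies in the $(R+c)$--neighborhood of $Z_\Delta$, so $C_R/\Delta$ is compact.

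\begin{lem}\label{lem:hull}
The facets $f$ of $C_R$ are compact. The balls $B_f$ form a locally finite family in $\Omega$, and their interiors cover $\Omega$. They all have radius $O(e^{-R})$. For each compact $A\subset\Omega$, those that meet $A$ have radius at least $\lambda e^{-R}$ when $R$ is large, with $\lambda>0$ independent of $R$.
\end{lem}

\begin{proof}
The distance from the wall of $f$ to $Z_\Delta$ lies between $R$ and $R+c$. So no ray in $Z_\Delta$ ends in $B_f$, and $B_f\subset\Omega$. The ideal points of $C_R$ are limit points, so $f$ is compact. There are finitely many orbits of facets, which gives local finiteness. A ray from $o$ to $\xi\in\Omega$ leaves $C_R$ through some facet $f$, and then $\xi\in\inte B_f$.

If $d$ is the distance from $o$ to the wall of $f$, then the radius of $B_f$ is comparable to $e^{-d}$, and $d\geq R$. For large $R$, the walls whose balls meet $A$ lie in a fixed compact subset of $\Hyp^4\cup\Omega$. Nearest point projection takes this subset to a bounded part of $Z_\Delta$. Hence $d-R$ is bounded above for these walls.
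\end{proof}

We come to the mirror construction. Suppose that $\Theta\leq\Delta$, and that $\cP$ is a $\Theta$--invariant set of facets of $C_R$ with finitely many $\Theta$--orbits. For $R'>R+c$, let $C$ be the intersection of $C_{R'}$ with the inner half-spaces of the members of $\cP$. It is a $\Theta$--invariant polyhedron containing $C_R$, and its facets are compact.

Each member of $\cP$ extends to a facet of $C$, which we call a \emph{pearl}. Let $\tilde V$ be the union of the pearls. The other facets of $C$ that meet $\tilde V$ are the \emph{mirrors}. They form a set $\cM$ with finitely many $\Theta$--orbits. Let $Y$ be the intersection of their inner half-spaces, and let $W_{\cM}\leq W$ be generated by the reflections in their walls. By Poincar\'e's polyhedron theorem, $W_{\cM}$ is the right-angled Coxeter group on $\cM$, and $Y$ is a strict fundamental domain for it. Since $\Theta$ preserves $Y$, we have
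\[\Lambda:=\langle W_{\cM},\Theta\rangle=W_{\cM}\rtimes\Theta,\qquad \Hyp^4/\Lambda=Y/\Theta.\]
Finally, set $D=W_{\cM}\cdot C$ and $\tilde P=W_{\cM}\cdot\tilde V$.

\begin{lem}[Mirror lemma]\label{lem:mirror}
Suppose that the nerve of $\cP$ is contractible. If $R'$ is large enough, then:
\begin{enumerate}
\item $\tilde V$ is contractible, and so is $\tilde V\cap f_1\cap\dots\cap f_m$ whenever the mirrors $f_1,\dots,f_m$ have a common point;
\item $D$ is a polyhedron, and $\tilde P$ is a component of $\partial D$;
\item there is a $\Lambda$--equivariant retraction $r\co D\to\tilde P$ with $r(C)=\tilde V$ and $r(f)\subset f$ for each mirror $f$;
\item $\tilde P$ is contractible, and $\tilde P/(\Lambda\cap W_0)$ is a closed orientable 3--manifold admitting a hyperbolic metric.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:walls}(3) the pearls have the same nerve as $\cP$, so $\tilde V$ is contractible. For a mirror $f$, let $\sigma(f)$ be the nonempty set of pearls meeting $f$.

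We claim that, for large $R'$, if the mirrors $f$ and $f'$ meet or coincide, then each $u\in\sigma(f)$ meets each $v\in\sigma(f')$. After translating by $\Theta$ we may assume that $u$ belongs to a fixed finite set. By local finiteness, the balls of $\cP$ disjoint from $B_u$ stay a definite distance from it, independent of $R'$. On the other hand, the walls of $f$ and $f'$ contain facets of $C_{R'}$, so the distance from $B_u$ to $B_v$ is $O(e^{-R'})$. This proves the claim.

Suppose now that $f$ meets $f'$, and that there are pearls $u\in\sigma(f)-\sigma(f')$ and $v\in\sigma(f')-\sigma(f)$. The walls of $f$ and $v$ are disjoint, and both meet the walls of $u$ and $f'$. By Lemma~\ref{lem:walls}, $u$ meets $f'$, which is a contradiction. So $\sigma(f)$ and $\sigma(f')$ are nested. If $f_1,\dots,f_m$ have a common point, it follows that $\bigcap_i\sigma(f_i)$ is a nonempty set of pairwise intersecting pearls. By Lemma~\ref{lem:walls}(3), $\tilde V\cap f_1\cap\dots\cap f_m$ is then a union of convex sets with a common point. This proves (1).

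At a point lying in $m$ mirrors and $k$ other facets, $C$ is modeled on $[0,\infty)^k\times[0,\infty)^m\times\R^{4-k-m}$, so $D$ is modeled on $[0,\infty)^k\times\R^{4-k}$. Thus $D$ is closed, connected and locally convex, hence convex. At a point of $\tilde V$ these $k$ facets are all pearls. So the connected set $\tilde P$ is open and closed in $\partial D$, which proves (2).

Triangulate $C$ by subdividing the tiles barycentrically. To a simplex $\tau$ assign the intersection of $\tilde V$ with all mirrors containing $\tau$. These sets are contractible by (1), and $\Theta$ permutes the simplices freely. By induction on skeleta, the identity of $\tilde V$ extends to a $\Theta$--equivariant map $C\to\tilde V$ taking each simplex into its assigned set. This map sends each mirror into itself, so it extends by reflection to $D$. This proves (3).

Being a retract of a convex set, $\tilde P$ is contractible. The group $\Lambda\cap W_0$ acts on it freely and cocompactly. The quotient is a boundary component of an orientable 4--manifold, so it is a closed orientable aspherical 3--manifold. Its fundamental group lies in $W$ and so contains no $\Z^2$. By geometrization it is hyperbolic.
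\end{proof}

\section{Knotted Necklaces \& Virtual Fibers}\label{necklace}

In this section we construct the pair $(G,H)$.

\subsection{A knotted necklace}\label{knot}

Fix a nontrivial $g\in W_0$ and take $\Delta=\langle g\rangle$. Then $\Omega\cong S^2\times\R$ and $\Omega/\Delta\cong S^2\times S^1$.

Mazur~\cite{mazur} exhibited a smooth knot in $S^2\times S^1$ that generates the fundamental group, and on which some surgery yields a homology sphere that is not simply connected. The fundamental group of its exterior is therefore not cyclic. Let $U\subset\Omega$ be the preimage of a closed tubular neighborhood of this knot. Then $U$ is the product of a disk with $\R$, and $\Omega-\inte U$ is not simply connected.

\begin{lem}\label{lem:necklace}
The mirror lemma can be applied, with $\Theta$ of finite index in $\Delta$, so that:
\begin{enumerate}
\item the pearls form a sequence $(u_i)_{i\in\Z}$ on which $\Theta$ acts by shifts, and $u_i$ meets $u_j$ exactly when $|i-j|\leq1$;
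\item $\partial C$ is simply connected, but $\partial C-\tilde V$ is not.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the facets of $C_R$ whose balls meet the core line of $U$. For large $R$ these balls lie in $\inte U$, by Lemma~\ref{lem:hull} and cocompactness. Their intersection graph is connected and locally finite, and $\Delta$ acts on it freely with finite quotient. Choose $k$ so large that the quotient by $\langle g^k\rangle$ has no loops or multiple edges.

In this quotient take a shortest closed path whose lifts are not closed. It is an embedded cycle without chords, since otherwise it would split into two shorter closed paths, one of which has the same property. It therefore lifts to a bi-infinite embedded path without chords, invariant under a nontrivial subgroup $\Theta\leq\Delta$. Let $\cP$ be the vertex set of this path. Its nerve is a line, so the mirror lemma applies and (1) holds.

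Radial projection from $o$ is a homeomorphism $\partial C\to\Omega$ taking each facet $f$ into $B_f$. We use it to identify the two spaces. Then $\tilde V\subset\inte U$, and $\tilde V$ contains a proper path running from one end of $U$ to the other. Linking number with this path is a class in $H^1(U-\tilde V;\Z)$ whose restriction generates $H^1(\partial U;\Z)$. Since $\partial U$ is homotopy equivalent to a circle, $U-\tilde V$ retracts onto $\partial U$. Hence $\Omega-\tilde V$ retracts onto $\Omega-\inte U$, which gives (2).
\end{proof}

Until the end of Section~\ref{trap}, the symbols $C,\tilde V,\cM,\Lambda,D,\tilde P,r$ refer to this necklace. Here $C/\Theta$ is compact, so $\Lambda$ acts cocompactly on the convex set $D$. Passing to a finite index subgroup of $\Theta$ makes $\Lambda$ smaller and changes nothing else.

\subsection{A fiber containing the core}\label{fiber}

We need the following facts about the Thurston norm $x$ on the first cohomology of a closed orientable hyperbolic 3--manifold. The classes of fibrations over the circle are the integral points in the open cones over certain top-dimensional faces of the unit ball, called fibered faces~\cite{thurston}. Pulling back to a finite cover multiplies $x$ by the degree~\cite[Corollary 6.13]{gabai}. Finally, by theorems of Agol~\cite[Theorem 5.1]{agol:rfrs},~\cite{agol:haken}, every nonzero integral class pulls back, in some finite cover, into the closed cone over a fibered face.

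\begin{lem}\label{lem:fiber}
After $\Theta$ is replaced by a finite index subgroup, there is a finite index subgroup $G\leq\Lambda\cap W_0$ such that:
\begin{enumerate}
\item every element of $G$ taking some point of $C$ into $C$ lies in $\Theta$;
\item $\tilde P/G$ fibers over the circle, and the fundamental group $H$ of the fiber meets $\Theta$ nontrivially.
\end{enumerate}
\end{lem}

\begin{proof}
The face $j_i=u_i\cap u_{i+1}$ is a compact right-angled polygon. It meets no third pearl, so its sides lie in mirrors. Let $\cR_i$ be the set of these mirrors, and let $W_{\cR_i}$ be the polygon reflection group they generate. Choose $m$ so that the members of $\cR_0$ are disjoint from those of $\cR_m$. Then shrink $\Theta$ so that each nontrivial element moves every mirror off itself, and also moves the union of the members of $\cR_0\cup\cR_m$ off itself.

Let $\varepsilon\co\Lambda\to(\Z/2)^{\cM/\Theta}$ be the homomorphism that kills $\Theta$ and sends the reflection in a mirror to the basis element for its orbit. Put $G_1=W_0\cap\ker\varepsilon$ and $P_1=\tilde P/G_1$. Note that $\Theta\leq G_1$. Suppose $w\theta\in G_1$, with $w\in W_{\cM}$ and $\theta\in\Theta$, takes a point of $C$ into $C$. Then $w$ fixes a point of $C$, so it is a product of reflections in distinct mirrors through that point. These lie in distinct $\Theta$--orbits, and $\varepsilon(w)=0$, so $w=1$. Thus (1) holds for every subgroup of $G_1$.

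For $i=0,m$, the set $\Lambda\cdot j_i$ is a disjoint union of planes in $\tilde P$, and it meets $\tilde V$ in $\Theta\cdot j_i$. The plane containing $j_i$ has stabilizer $W_{\cR_i}$. It covers an embedded closed orientable surface $S_i\subset P_1$, whose fundamental group is the commutator subgroup of $W_{\cR_i}$. A $\Theta$--invariant line running through the pearls in order covers a loop that crosses each of $S_0$ and $S_m$ exactly once. We may therefore orient the two surfaces so that their dual classes $\alpha,\beta\in H^1(P_1;\Z)$ satisfy
\[\alpha(\theta_0)=1,\qquad\beta(\theta_0)=-1,\]
where $\theta_0$ generates $\Theta$.

We claim that
\begin{equation}\label{eq:add}
x(\alpha+\beta)=x(\alpha)+x(\beta).
\end{equation}
By the choice of $\Theta$, there is a retraction $\Lambda\to W_{\cR_0}*W_{\cR_m}$ that kills $\Theta$ and the reflections in all mirrors outside $\Theta\cdot(\cR_0\cup\cR_m)$. It takes $G_1$ into the commutator subgroup of the target. By Kurosh's theorem, that subgroup has $\pi_1(S_0)*\pi_1(S_m)$ as a free factor. We obtain a map from $P_1$ to the space formed by joining $S_0$ to $S_m$ with an arc, and this map carries $[S_0]$ and $[S_m]$ to the two fundamental classes.

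Given a surface dual to $\alpha+\beta$, make this map transverse to the midpoint of the arc, and surger the surface along the preimage. Surgery does not increase the complexity $\chi_-$, which is minus the Euler characteristic of the non-spherical components. The result consists of two surfaces, possibly disconnected, mapping with degree one to $S_0$ and to $S_m$. By Kneser's inequality,
\[x(\alpha+\beta)\geq|\chi(S_0)|+|\chi(S_m)|\geq x(\alpha)+x(\beta),\]
and~\eqref{eq:add} follows.

Pass to a finite cover $\tilde P/G$ in which $\alpha+\beta$ lies in the closed cone over a fibered face. Equation~\eqref{eq:add} still holds there. The closed cone is the set where $x$ agrees with a certain linear functional $e\leq x$. So~\eqref{eq:add} forces both $\alpha$ and $\beta$ to lie in it. These classes have opposite signs on a generator of $\Theta\cap G$. Hence the open cone contains classes of both signs on this generator, and so contains a primitive integral class $\phi$ vanishing on it. Take $H=\ker\phi$.
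\end{proof}

\section{Trapping a Loop}\label{trap}

Fix $G$, $H$ and $\phi\co G\to\Z$ as in Lemma~\ref{lem:fiber}, and let $S$ be the fiber. Set $M=\Hyp^4/H$, and let $\rho\co M\to D/H$ be the nearest point retraction. We will find a loop that is null-homotopic in $M$ and can be pushed straight out to infinity, but whose null-homotopies must keep returning to a fixed compact set.

\begin{prop}\label{prop:trap}
There are a compact set $K\subset M$ and a proper map $\Pi\co\R^2\to M$ such that:
\begin{enumerate}
\item the image of $\rho\circ\Pi$ is compact;
\item $\Pi$ takes every sufficiently large circle about the origin to a loop in $M-K$ that is not null-homotopic in $M-K$.
\end{enumerate}
\end{prop}

We first examine the boundary of a single chamber. We then use it to build a space that detects the loop.

\subsection{The boundary of a chamber}\label{chamber}

Put $\Theta'=\Theta\cap H$. By Lemma~\ref{lem:fiber}, $C/\Theta'$ is compact and embeds in $M$. This is where the choice of fiber matters. The boundary of $C/\Theta'$ is a closed orientable 3--manifold with fundamental group $\Theta'\cong\Z$. Write it as
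\[V\cup Q\cup E,\]
where $V$, $Q$ and $E$ are the images of the pearls, the mirrors, and the remaining facets. These are compact 3--manifolds, and $V\cap E=\emptyset$. Let $T=\partial V=V\cap Q$ and $E^+=Q\cup E$.

\begin{lem}\label{lem:chamber}
The manifold $V$ is a solid torus whose core generates $\Theta'$, and $Q\cong T\times[0,1]$ is a collar of $T$ in $E^+$. The homomorphism $\pi_1(E^+)\to\Theta'$ is not injective, and $T$ is incompressible in $E^+$.
\end{lem}

\begin{proof}
Since $\tilde V$ is contractible, $V$ is orientable and homotopy equivalent to a circle, so it is a solid torus. By Lemma~\ref{lem:mirror}(1), corresponding intersections in the families $\{f\}_{f\in\cM}$ and $\{f\cap\tilde V\}_{f\in\cM}$ are either both empty or both contractible. Hence $T\to Q$ is a homotopy equivalence. So $Q$ is a compact orientable aspherical 3--manifold with fundamental group $\Z^2$, and is therefore a product~\cite[Chapter 10]{hempel}. Its second boundary component is $Q\cap E$.

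The kernel of $\pi_1(E^+)\to\Theta'$ is $\pi_1(\partial C-\tilde V)$, which is nontrivial by Lemma~\ref{lem:necklace}.

Suppose that $T$ has a compressing disk in $E^+$. Its boundary is trivial in $\Theta'$, so it is a meridian of $V$. The union of $V$ with a neighborhood of the disk is then a punctured $S^2\times S^1$. The complement of this union is simply connected, because the total fundamental group is $\Z$. Now $E^+$ is this complement with a 1--handle attached, so $\pi_1(E^+)\cong\Z$. As it surjects onto $\Theta'$, it also injects, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:trap}}\label{trapproof}

Identify $\tilde P/H$ with $S\times\R$. The retraction of Lemma~\ref{lem:mirror} descends to a map
\[r\co D/H\to S\times\R.\]
It is proper, since it is the lift to infinite cyclic covers of a map between compact manifolds. The boundary of $D/H$ consists of $S\times\R$ together with a closed set $F$ disjoint from it, and $E\subset F$. Choose $a<b$ with $V\subset S\times(a,b)$, and set
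\[K=F\cap r^{-1}(S\times[a,b]).\]
This is a compact neighborhood of $E$ in $F$. The map $r$ takes its frontier in $F$ into $S\times\{a,b\}$.

We next build the target space. Let
\[X=\big(S\times[a,b]-\inte V\big)\cup_T E^+,\]
and form $X^*$ by gluing $X$ to an intact copy of $S\times\R$ along $S\times\{a,b\}$. Then $X^*$ deformation retracts to the manifold obtained from $S\times S^1$ by replacing $V$ with $E^+$. The torus $T$ is incompressible in $(S\times S^1)-\inte V$. Indeed, the core of $V$ has infinite order, so a compressing disk would be bounded by a meridian, and would produce a non-separating sphere in $S\times S^1$. By Lemma~\ref{lem:chamber} and van Kampen's theorem, $\pi_1(E^+)$ injects into $\pi_1(X^*)$.

The map $r$ preserves each translate of $C$ and of each mirror. Consequently it takes $K-\inte E$ into $S\times[a,b]-\inte V$, and it takes $\partial E$ into $T$. Its restriction to $Q$ is a retraction onto $T$, so $r|\partial E$ is homotopic in $Q$ to the inclusion. By homotopy extension there is a map
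\[p\co K\to X\]
that equals $r$ on $K-\inte E$, and whose restriction $E\to E^+$ is homotopic to the inclusion.

Define $\Phi\co M-K\to X^*$ by
\[\Phi(y)=\begin{cases}p(\rho(y))\in X&\text{if }\rho(y)\in K,\\ r(\rho(y))\in S\times\R&\text{otherwise.}\end{cases}\]
We check that $\Phi$ is continuous. The first formula is used on a closed subset of $M-K$. A point $y$ of this subset lies outside $D/H$, since $K$ itself has been removed. So $\rho$ takes a neighborhood of $y$ into $F$. If $y$ is also a limit of points where the second formula is used, then $\rho(y)$ lies in the frontier of $K$ in $F$. There the two formulas give the same point of $S\times\{a,b\}$.

By Lemma~\ref{lem:chamber} there is a loop $\gamma\subset E$ that is essential in $E^+$ and trivial in $\Theta'$. It lifts to a loop in $\partial D$. Push this lift slightly out of $D$, along rays from an interior point, and project to $M$. We get a null-homotopic loop $\gamma_0$ outside $D/H$ such that $\rho\circ\gamma_0$ is homotopic to $\gamma$ in $K$. For $s\geq0$, obtain $\gamma_s$ by moving each point $y$ of $\gamma_0$ a distance $s$ further along the geodesic from $\rho(y)$ through $y$. Then $\rho\circ\gamma_s=\rho\circ\gamma_0$, and $\gamma_s$ lies at distance at least $s$ from $D/H$.

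Let $\Pi$ be a null-homotopy of $\gamma_0$ on the unit disk, and let it equal $\gamma_s$ on the circle of radius $1+s$. This map is proper and satisfies (1). For each $s$, the loop $\Phi\circ\gamma_s=p\circ\rho\circ\gamma_0$ is homotopic in $X$ to $\gamma\subset E^+$, so it is essential in $X^*$. Hence $\gamma_s$ is essential in $M-K$, which is (2). \qed

\section{Proof of Theorem~\ref{thm:main}}\label{proof}

It remains to enlarge $H$ to a 3--manifold group and to apply Proposition~\ref{prop:trap}. The group $G$ acts cocompactly on $D$, so it is convex cocompact. From now on $\Omega$ and $C_R$ are defined using $\Delta=G$.

\begin{lem}\label{lem:slab}
For large $R$, there is an $H$--invariant set of facets of $C_R$ that has finitely many $H$--orbits and contractible nerve.
\end{lem}

\begin{proof}
Radial projection from an interior point identifies $\partial D$ with $\Omega$. Let $\Omega_0$ be the component corresponding to $\tilde P$. It is contractible and $G$--invariant, so $\Omega_0/G$ is a closed aspherical 3--manifold with fundamental group $G$. By Stallings's fibration theorem~\cite[Chapter 11]{hempel}, there is a smooth function $h\co\Omega_0\to\R$ without critical points such that $h(\delta\xi)=h(\xi)+\phi(\delta)$ for all $\delta\in G$.

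Let $L$ be the nerve of the facets of $C_R$ whose balls lie in $\Omega_0$. It is a 3--manifold, because each facet is a compact simple polytope. It is also the nerve of the cover of $\Omega_0$ by the open balls, so it is contractible. Work in the upper half-space model, with coordinates $(\xi,z)\in\R^3\times(0,\infty)$ and with $\infty$ a limit point of $G$. Let $c_f$ and $r_f$ be the Euclidean center and radius of $B_f$.

We first show that $f\mapsto c_f$ extends linearly to an embedding $L\to\R^3$. Adjacent balls are orthogonal, so $|c_f-c_{f'}|^2=r_f^2+r_{f'}^2$. Thus the image of a simplex is isometric to the convex hull of mutually orthogonal vectors of lengths $r_f$. In particular it is nondegenerate, and its altitudes are at least the smallest of these radii. Given a point of $L$ with barycentric coordinates $t_f$, the function
\[\sum_f t_f\big(|\xi-c_f|^2+z^2-r_f^2\big)\]
is nonnegative on $C_R$, and vanishes there exactly on the face $\bigcap_{t_f>0}f$. Its zero set is therefore a supporting hemisphere of $C_R$, centered at $\sum t_fc_f$. There is at most one such hemisphere with a given center. So the center determines the face, hence the simplex, and hence the point of $L$. By invariance of domain, the star of $f$ is a neighborhood of $c_f$ in $\R^3$.

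Let $a_f$ be the average of the maximum and the minimum of $h$ on $B_f$. Then $a_{\delta f}=a_f+\phi(\delta)$. For large $R$, adjacent vertices lie in distinct $G$--orbits and their values differ by less than $1$. After an arbitrarily small equivariant perturbation, adjacent vertices have distinct values. Extend $a$ linearly over $L$. The \emph{descending link} of $f$ is the subcomplex of its link spanned by the vertices of smaller value, and the \emph{ascending link} is defined similarly.

We claim that both are contractible when $R$ is large. It suffices to consider facets $f$ whose balls meet a fixed compact subset of $\Omega_0$. By Lemma~\ref{lem:hull}, the radii of $B_f$ and its neighbors are comparable to $e^{-R}$. At each vertex of the star of $f$, the value of $a$ differs by $O(e^{-2R})$ from the linear Taylor polynomial of $h$ at $c_f$. By the bound on altitudes, the gradient of $a$ on each tetrahedron of the star is $\nabla h(c_f)+O(e^{-R})$.

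Extend $a-a_f$ from the star to $\R^3$ by homogeneity about $c_f$. For large $R$ this function increases at a definite rate in the direction $\nabla h(c_f)$. The set where it is negative is thus the region below the graph of a continuous function on a plane, and is contractible. This set is the product of an open ray with the part of the link where $a<a_f$, and that part deformation retracts to the descending link. The same argument applies to the ascending link, which proves the claim.

Let $J\subset L$ be the subcomplex spanned by the vertices with $0\leq a_f\leq1$. It is $H$--invariant and $J/H$ is finite. The set of values $a_f$ is closed and discrete. We recover $L$ from $J$ by adding the vertices with $a_f>1$ in increasing order, and then those with $a_f<0$ in decreasing order. Each addition cones off a descending or an ascending link. Hence $J\to L$ is a homotopy equivalence, and the vertices of $J$ form the required set.
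\end{proof}

Apply the mirror lemma to this set of facets, with $\Delta=G$ and $\Theta=H$. Write $Y'$ and $\Lambda'$ for the resulting fundamental domain and group, and put
\[\Gamma=\Lambda'\cap W_0.\]
Then $H\leq\Gamma\leq\pi_1(N)$. By Lemma~\ref{lem:mirror}(4), $\Gamma$ is the fundamental group of a closed orientable hyperbolic 3--manifold. The following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lem}\label{lem:wild}
Neither $\Hyp^4/H$ nor $\Hyp^4/\Gamma$ is tame.
\end{lem}

\begin{proof}
Let $M'$ be either manifold. We first find a closed set $A\subset M$ and proper maps $\iota\co A\to M'$ and $q\co M'\to M$, such that $q\circ\iota$ is the inclusion and $\rho(M-A)$ is relatively compact. If $M'=M$, take $A=M$ and the identity maps. If $M'=\Hyp^4/\Gamma$, take $A=Y'/H$. Let $\iota$ be induced by $Y'\subset\Hyp^4$, and let $q$ be the finite orbifold covering
\[\Hyp^4/\Gamma\to\Hyp^4/\Lambda'=Y'/H\subset M.\]
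The set $M-A$ is the image of finitely many half-spaces whose balls at infinity lie in $\Omega$. Each of these has bounded projection to $D$, as required.

Choose $t\in G$ with $\phi(t)=1$. It acts on $M$ by an isometry commuting with $\rho$, and $\langle t\rangle$ acts properly on $D/H$. Let $K$ and $\Pi$ be given by Proposition~\ref{prop:trap}. By part (1) of that proposition, the images of the maps $\rho\circ t^k\circ\Pi$ leave every compact set as $k\to\infty$. So for large $k$ the image of $t^k\circ\Pi$ lies in $A$, and the images of the proper maps
\[\Pi_k=\iota\circ t^k\circ\Pi\co\R^2\to M'\]
leave every compact subset of $M'$.

Suppose that $M'$ is the interior of a compact manifold. Let $O\subset M'$ be the interior of a collar of the boundary, so that $M'-O$ is compact. Fix $k$ so large that $\Pi_k(\R^2)\subset O$. Next choose a thinner collar $O'\subset O$ disjoint from the compact set $q^{-1}(t^kK)$. The inclusion $O'\to O$ is a homotopy equivalence.

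Since $\Pi_k$ is proper, it takes each sufficiently large circle to a loop in $O'$. This loop bounds a disk in $O$, and hence bounds one in $O'$. Applying $t^{-k}\circ q$, we find that the image of the same circle under $\Pi$ is null-homotopic in $M-K$. This contradicts Proposition~\ref{prop:trap}(2).
\end{proof}

\end{document}
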